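\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mis}{\mathsf{m}}
\newcommand{\f}{\mathsf{f}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MCP}{\mathrm{MCP}}
\newcommand{\cut}{\mathrm{Cut}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{Tr}

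\title[Measure contraction and Li--Yau inequalities]{Measure contraction and Li--Yau inequalities in sub-Riemannian geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the measure contraction property holds for some dimension if and only if the heat flow satisfies the Li--Yau inequality $-\Delta\log u\le N/2t$ for some $N$. Both are equivalent to a sub-Laplacian comparison theorem and to a matrix Harnack inequality. The result covers all compact sub-Riemannian manifolds of step two and, in any step, compact manifolds and Carnot groups whose distance is Lipschitz at all scales. Abnormal geodesics are allowed, and no symmetry or Bochner inequality is assumed. As an application, the Li--Yau inequality holds on all compact contact manifolds, all compact real-analytic structures of step two and all Lipschitz Carnot groups, while it fails on a compact smooth structure of step two.
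\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A lower bound on the Ricci curvature can be observed along geodesics or along the heat flow. The two basic statements are the Laplacian comparison theorem and the inequality of Li and Yau \cite{LY}. Throughout, $\f_x=\frac12 d(x,\cdot)^2$, and $\cut(x)$ is the complement of the open set where $\f_x$ is smooth.

\begin{theorem}\label{t:riem}
Let $M$ be a complete Riemannian manifold of dimension at most $N$ with non-negative Ricci curvature. Then
\begin{equation}\label{eq:comp}
\Delta\f_x\le N\qquad\text{outside }\cut(x)\cup\{x\},\qquad\forall x\in M,
\end{equation}
and every positive solution of $\partial_tu=\Delta u$ satisfies
\begin{equation}\label{eq:LY}
-\Delta\log u=|\nabla\log u|^2-\partial_t\log u\le\frac N{2t},\qquad\forall t>0.
\end{equation}
\end{theorem}

Both conclusions come from the Bochner formula. In sub-Riemannian geometry this common origin is lost, and the two have been pursued by different methods. Inequality \eqref{eq:comp} belongs to the Hamiltonian theory of curvature. Barilari and Rizzi \cite{BR20} derive it from curvature bounds, by comparison with linear-quadratic control problems, and relate it to distortion coefficients and to the measure contraction property. Estimates for the heat flow are instead derived from generalized curvature-dimension inequalities \cite{BG}. That method requires additional structure, and it replaces $\partial_t\log u$ in \eqref{eq:LY} by $\alpha\,\partial_t\log u$ with $\alpha>1$.

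The aim of this paper is to connect the two theories. We show that, on a large class of sub-Riemannian manifolds, \eqref{eq:comp} and \eqref{eq:LY} are equivalent up to a change of $N$. In this class neither of them is automatic, not even on compact manifolds.

\subsection{Sub-Riemannian structures and heat flow}

Let $M$ be a connected $n$-dimensional manifold without boundary, with smooth bracket-generating vector fields $X_1,\dots,X_k$ and a smooth positive measure $\mis$. The rank may vary. Let $d$ be the sub-Riemannian distance, $d_x=d(x,\cdot)$, and
\[
\nabla u=\sum_{i=1}^k(X_iu)X_i,\qquad \Delta=\dv_\mis\nabla=\sum_{i=1}^k\big(X_i^2+\dv_\mis(X_i)X_i\big).
\]
\emph{We always assume that $M$ is either compact, or a Carnot group} with Haar measure and with a left-invariant basis $X_1,\dots,X_k$ of the first layer. The heat kernel is $p_t(x,y)$. A \emph{positive solution} is a function $u=e^{t\Delta}f$, where $f\ge0$ is bounded and not almost everywhere zero.

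Following \cite{Ohta}, $M$ has the \emph{measure contraction property} $\MCP(0,N)$ if the following holds for every $x$ and every bounded Borel set $A$ with $\mis(A)>0$. There is a random minimizing geodesic $\gamma:[0,1]\to M$ starting from $x$, such that $\gamma(1)$ is uniformly distributed in $A$ and the law of $\gamma(s)$ is at most $s^{-N}\mis/\mis(A)$ for $s\in(0,1]$. On our spaces, $\MCP(K,N)$ for some $K$ implies $\MCP(0,N')$ for some $N'$, so we only consider $K=0$.

Let $r$ be the maximal step. We extend $X_1,\dots,X_k$ to the list $\{X_a\}$ of all their iterated brackets of length $|a|\le r$.

\begin{definition}\label{d:lip}
$M$ is \emph{Lipschitz at all scales} if each $d_x$ is locally Lipschitz in charts on $M\setminus\{x\}$ and, for a constant $C$ independent of $x$ and $a$,
\[
|X_ad_x|\le C\,d_x^{\,1-|a|}\qquad\text{almost everywhere.}
\]
\end{definition}

Every compact structure of step two has this property, because its squared distance is Lipschitz in charts on $M\times M$ \cite{AL}. By homogeneity, a Carnot group has it if and only if $d$ is locally Lipschitz off the diagonal. These are the \emph{Lipschitz Carnot groups} of \cite{BaRi}.

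\subsection{The equivalence theorem}

Our main result is the following.

\begin{theorem}\label{t:main}
Assume that $M$ is Lipschitz at all scales, for instance that $M$ has step two. The following are equivalent.
\begin{itemize}
\item[(i)] $\MCP(0,N)$ holds for some $N$.
\item[(ii)] The sub-Laplacian comparison \eqref{eq:comp} holds for some $N$.
\item[(iii)] For some $N$, all positive solutions satisfy the Li--Yau inequality \eqref{eq:LY}.
\item[(iv)] For some $C$, all positive solutions satisfy the matrix Harnack inequality
\[
\sum_{i,j=1}^kv_iv_j\,X_iX_j\log u\ge-\frac Ct\,|v|^2,\qquad\forall v\in\R^k,\ t>0.
\]
\item[(v)] $M$ is uniformly controllable, in the sense of Definition \ref{d:uc}.
\end{itemize}
\end{theorem}

Condition (v) concerns the control system obtained by linearization along a short normal geodesic. It asks that unit horizontal vectors be reached at bounded cost. It is thus a bound on the value of a linear-quadratic problem with zero potential, and it involves neither the curvature nor the measure.

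\begin{rmk}\label{r:N}
The implications (iii)$\Rightarrow$(i)$\Rightarrow$(ii) preserve $N$. The converse cannot preserve it: the Heisenberg group satisfies $\MCP(0,5)$, but \eqref{eq:LY} fails there for $N=5$ (Section \ref{s:heis}). Our constants in (iii) and (iv) are not explicit.

The implication (iii)$\Rightarrow$(ii) follows at once from the small-time limit \eqref{eq:leandre}, with no Lipschitz assumption. The content of the theorem is the opposite direction. We do not know whether the Lipschitz assumption can be removed from it when $r\ge3$.
\end{rmk}

Integrating (iii) along geodesics as in \cite{LY}, and applying \eqref{eq:leandre} to (iv), we obtain two further consequences of measure contraction.

\begin{cor}
Assume that $M$ is Lipschitz at all scales and has a measure contraction property. Then, for some $N$, all positive solutions satisfy
\[
u(s,x)\le u(t,y)\Big(\frac ts\Big)^{N/2}\exp\Big(\frac{d(x,y)^2}{4(t-s)}\Big),\qquad 0<s<t.
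\]
Moreover $\sum v_iv_jX_iX_j\f_x\le C|v|^2$ in the sense of distributions, uniformly in $x$.
\end{cor}

\subsection{Logarithmic derivatives of the heat kernel}

The first half of the proof shows that the Lipschitz regularity of the distance passes to the heat kernel, in all directions. The estimate is uniform across the diagonal, the cut locus and the endpoints of abnormal geodesics.

\begin{theorem}\label{t:log}
$M$ is Lipschitz at all scales if and only if there is $C$ such that, for all $x\in M$ and $t\in(0,1]$, the function $p=p_t(x,\cdot)$ satisfies
\begin{equation}\label{eq:log}
\frac{|X_ap|}p\le C\,\frac{(d_x+\sqrt t)^{2-|a|}}t,\qquad
\frac{|X_aX_{a'}p|}p\le C\,\frac{(d_x+\sqrt t)^{4-|a|-|a'|}}{t^2}.
\end{equation}
\end{theorem}

In particular, on a compact manifold of step two, the functions $t\log p_t(x,\cdot)$, $t\le1$, are uniformly Lipschitz for any Riemannian metric.

\subsection{Examples}

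Theorem \ref{t:main} turns results on measure contraction into results on the heat equation.

\begin{theorem}\label{t:app}
The Li--Yau inequality \eqref{eq:LY} and the matrix Harnack inequality hold, with suitable constants,
\begin{itemize}
\item[(a)] on every compact manifold with a fat distribution, in particular on all compact contact and $3$-Sasakian manifolds, with any smooth measure;
\item[(b)] on every compact real-analytic structure of constant rank and step two, with any smooth measure;
\item[(c)] on every Lipschitz Carnot group, including some of step three.
\end{itemize}
There is a compact, smooth, equiregular structure of step two, without non-trivial abnormal minimizers, on which \eqref{eq:LY} fails for every $N$ and every smooth measure.
\end{theorem}

\subsection{Idea of the proof}

Fix $x,y$, take $d(x,y)$ as unit of length, and let $\eps\simeq\sqrt t/d(x,y)$. The heat kernel is an average over Brownian paths whose fluctuations have size $\eps$. To bound its horizontal Hessian we move $y$, and we compensate by a variation of the path. Near an abnormal geodesic the linearized system degenerates, so that compensation may be very expensive.

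Theorem \ref{t:log} allows an error in the compensation, which regularizes the controllability Gramian by $\eps^2$. The same theorem implies that a typical path solves the geodesic equation up to $O(\eps)$, with a bounded covector. The two scales match. Hence the regularized cost along a typical path is bounded by the exact cost along a geodesic, and the latter is bounded by \eqref{eq:comp}.

\subsection{Related literature}

Measure contraction was proved for Heisenberg groups in \cite{Juillet}, for compact fat structures in \cite{BMR}, and for analytic structures of step two and Lipschitz Carnot groups by Badreddine and Rifford \cite{BaRi}. For results under curvature bounds see \cite{BR20} and its references. It fails for the Engel group \cite{BoRi}, and for a smooth structure of step two found by Rizzi and Zhang \cite{RZ}. Condition (v) is modelled on the key lemma of \cite{BaRi}, and the example of \cite{RZ} rests on its failure.

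The matrix Harnack inequality is due to Hamilton \cite{Ham}. On compact Riemannian manifolds \eqref{eq:LY} always holds for some $N$ \cite{Zhang}, in contrast with the last statement of Theorem \ref{t:app}. Subelliptic Li--Yau estimates with $\alpha>1$ appear in \cite{CY,BBBQ,BG}; see \cite{CCL} for higher step under a curvature-dimension assumption. The recent preprint \cite{LYD} studies Li--Yau inequalities on Dirichlet spaces, with applications to Carnot groups of every step. By Remark \ref{r:N} and \cite{BaRi,BoRi}, an estimate valid on all Carnot groups must have $\alpha>1$. Neel and Sacchelli \cite{NS} bound logarithmic derivatives of the heat kernel away from the diagonal and from abnormal minimizers.

We use several established ideas: the relation between the index of the second variation and the regularity of the distance \cite{ASar,AL}, Bismut's integration by parts with the control of least norm \cite{Bismut}, and the Gaussian isoperimetric inequality \cite{Borell}.

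\subsection{Structure of the paper}

Section \ref{s:lin} introduces the linearized systems and proves (ii)$\Rightarrow$(v). Theorem \ref{t:log} is proved in Section \ref{s:log}, and (v)$\Rightarrow$(iv) in Section \ref{s:matrix}. Section \ref{s:end} completes the proof of Theorem \ref{t:main}, and Section \ref{s:app} contains the applications. Appendix \ref{s:prel} collects the standard facts on heat kernels and stochastic flows. Its notation is used from Section \ref{s:prooflog} onwards.

\section{Linearized control systems}\label{s:lin}

Let $\rho_0$ be the diameter of $M$ in the compact case. On a Carnot group let $\rho_0=1$; there, dilations reduce our heat kernel estimates to $d(x,y)\le1$ and $t\le1$. Unless stated otherwise, the positive constants $c,C$ do not depend on points, times, paths, or on the parameters $\rho,\eps$ below.

\subsection{Rescaling}

For $0<\rho\le\rho_0$ put $Z_a=\rho^{|a|}X_a$. The fields $Z_1,\dots,Z_k$ define the distance $d_\rho=d/\rho$. By the scaling theorem of Nagel, Stein and Wainger (\cite{NSW}, see also \cite[Ch.~3]{Street}), every $y\in M$ is the origin of a chart with range the unit ball $\B\subset\R^n$, in which, uniformly in $y$ and $\rho$,
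\begin{equation}\label{eq:chart}
\|Z_a\|_{C^j(\B)}\le C_j,\qquad\sum_a\la\eta,Z_a\ra^2\ge c|\eta|^2,\qquad c|z-z'|\le d_\rho(z,z')\le C|z-z'|^{1/r}.
\end{equation}
Shrinking the chart, we assume $d_\rho(0,\cdot)\le1/2$ on $\B$. We identify $y$ with $0$. The symbol $\partial$ and the norms of vectors and covectors refer to this chart.

\subsection{Variations of a control}

Let $H=L^2([0,1],\R^k)$, with norm $\|\cdot\|$, and let $Jh(s)=\int_0^sh$. For $b\in H$ let $\varphi^b_s$ be the flow of $\sum b_i(s)Z_i$, and let $F_i(s)=(\varphi_s^b)^*Z_i$, $i\le k$, be the pulled-back vector fields. For bounded $\|b\|$ they are bounded in every $C^j(\B)$ and $\frac12$-H\"older in $s$, by \eqref{eq:ufg}. Put $F_h(s)=\sum h_i(s)F_i(s)$, let $\psi_s^h$ be its flow, and let $\psi^h=\psi^h_1$. The variation of constants formula reads
\begin{equation}\label{eq:var}
\varphi_s^{b+h}=\varphi_s^b\circ\psi_s^h.
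\end{equation}
For small $z$ and $\|h\|_{L^1}$, the map $(z,h)\mapsto\psi^h(z)$ has uniformly bounded derivatives, and
\begin{equation}\label{eq:exp}
\psi^h(z)=z+Kh+q(h)+O\big(|z|\,\|h\|_{L^1}+\|h\|_{L^1}^3\big),
\end{equation}
where, with all fields evaluated at $0$,
\[
Kh=\int_0^1F_h(s)\,ds,\qquad q(h)=\iint_{s'<s}\partial F_h(s)\,F_h(s')\,ds'ds.
\]
Notice that $|q(h)|\le C\|h\|_{L^1}^2$. We write $F_i^b,K^b,q^b$ when the control must be specified.

The control of the normal geodesic with initial covector $\eta\in T_y^*M$ is characterized by $b=(K^b)^*\eta$. For this control we write $F^\eta_i,K^\eta$. By homogeneity, $F_i^{\sigma\eta}(s)=F_i^\eta(\sigma s)$.

\begin{definition}\label{d:uc}
$M$ is \emph{uniformly controllable} if there are $\sigma_0,C>0$ such that, for all $y\in M$, $\rho\le\rho_0$, $|\eta|\le\sigma_0$ and $i\le k$,
\begin{equation}\label{eq:uc}
|\la\zeta,Z_i(0)\ra|\le C\,\|(K^\eta)^*\zeta\|,\qquad\forall\zeta\in T_y^*M.
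\end{equation}
Equivalently, $Z_i(0)=K^\eta h$ for some $h$ with $\|h\|\le C$.
\end{definition}

\subsection{From comparison to controllability}

\begin{prop}\label{p:uc}
If \eqref{eq:comp} holds, then $M$ is uniformly controllable.
\end{prop}

\begin{proof}
Ample covectors form a non-empty Zariski open subset of $T_y^*M$ \cite[Sec.~5.2]{ABR}, and for them $K=K^\eta$ is onto. Since \eqref{eq:uc} is a closed condition on $\eta$, we may assume that $K$ is onto and $b=K^*\eta\neq0$. For small $\sigma_0$ we have $\|b\|\le C\sigma_0$. Let $x=\varphi_1^b(y)$ and $\f=\frac12d_\rho(x,\cdot)^2$. By \eqref{eq:var},
\[
\f(z)=\min\big\{\tfrac12\|b+h\|^2\ :\ \psi^h(z)=0\big\}.
\]
For $z$ close to $0$ the minimizers satisfy $\|h\|\le C\sigma_0$. For every such admissible $h$, formula \eqref{eq:exp} gives $Kh=-z+O(|z|^2+\|h\|^2)$. Since $\la b,h\ra=\la\eta,Kh\ra$, we obtain, for $\sigma_0$ small,
\begin{equation}\label{eq:growth}
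\tfrac12\|b+h\|^2\ge\tfrac12\|b\|^2-\la\eta,z\ra+\tfrac14\|h\|^2-C|z|^2.
\end{equation}
Hence $h=0$ is the only minimizer for $z=0$, it is non-degenerate, and minimizers tend to $0$ as $z\to0$. Since $K$ is onto, the implicit function theorem applies to the Lagrange multiplier equations. It shows that the minimizer $h_z$ is unique and smooth in $z$ near $0$. Thus $y\notin\cut(x)\cup\{x\}$, and $\partial\f(0)=-\eta$.

Let $h^i$ be the derivative of $h_z$ along $Z_i$ at $0$. Then $Kh^i=-Z_i(0)$, and \eqref{eq:growth} gives $Z_i^2\f(0)\ge\frac12\|h^i\|^2-C$. On the other hand,
\[
\sum_i\big(Z_i^2\f+\rho\dv_\mis(X_i)Z_i\f\big)(0)=\Delta\f_x(y)\le N.
\]
Therefore $\sum_i\|h^i\|^2\le2N+C$.
\end{proof}

\section{Logarithmic derivatives of the heat kernel}\label{s:log}

\subsection{Non-degeneracy of almost minimizers}

\begin{definition}
Let $K$ be a linear map and $q$ a quadratic map, from a Hilbert space to $\R^n$. The pair $(K,q)$ is \emph{non-degenerate} if, for every $\eta\ne0$, either $K^*\eta\ne0$, or $\la\eta,q\ra$ is negative definite on a subspace of dimension $3n+7$.
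\end{definition}

This is an open condition on $(K,q)$.

\begin{lemma}\label{l:geom}
Let $M$ be Lipschitz at all scales. There are $\kappa\in(0,\frac12)$, a finite-dimensional space $E\subset H$ of step functions, and a compact set $\KK$ of non-degenerate pairs on $E$, with the following property. For all $y,\rho,b$ such that
\begin{equation}\label{eq:almost}
\|b\|\le1+\kappa,\qquad d_\rho(y,\varphi_1^b(y))\ge1-2\kappa,
\end{equation}
the set $\KK$ contains the $\kappa$-neighbourhood of $(K^b,q^b)|_E$.
\end{lemma}

\begin{proof}
The pair $(K^b,q^b)$ is determined by the $1$-jets at $0$ of the $F_i^b(s)$. These form a bounded and equicontinuous family of functions of $s$. Let $\mathcal C$ be the compact set of their uniform limits along sequences $(y_j,\rho_j,b_j)$ satisfying \eqref{eq:almost} with $\kappa_j\to0$. It suffices to prove that each element of $\mathcal C$ defines a non-degenerate pair on $H$. Indeed, for each element and each unit $\eta$, one of the two open alternatives then holds on some finite-dimensional space of step functions. By compactness a single $E$ works for all of them. We take for $\KK$ a small compact neighbourhood of the restricted pairs, and then $\kappa$ small.

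Fix such a sequence. Passing to a subsequence, the fields $Z_a$ converge smoothly on $\B$, and $b_j$ converges weakly to some $b$. By \eqref{eq:chart} and the convergence of trajectories, the distances $d_{\rho_j}$ converge uniformly near $0$ to the distance $d_\infty$ of the limit fields. Definition \ref{d:lip} reads $|Z_ad_\rho(x,\cdot)|\le Cd_\rho(x,\cdot)^{1-|a|}$. Hence, near $0$, $d_\infty$ is locally Lipschitz off the diagonal. By \eqref{eq:almost}, $|b_j|\to1$ in $L^2$, and the trajectory $\gamma$ of $b$ is a unit speed minimizer of $d_\infty$ on a short interval $[0,\tau]$. On controls supported in $[0,\tau]$, the limit pair $(K,q)$ is the pair of $b$ for the limit structure. From now on we work with this structure and these controls, and constants may depend on them.

Since $d_\infty(0,\cdot)^2$ is Lipschitz near $\gamma(\tau)$, for small $h$ we have
\[
\|b+h\|^2\ge\|b\|^2-C|\psi^h(0)|.
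\]
By \eqref{eq:exp}, $b$ is orthogonal to $\ker K$. Thus $b=K^*\lambda$ on $[0,\tau]$ for some $\lambda$.

Let $|\eta|=1$ and $K^*\eta=0$. Let $I=[s_0,s_1]\subset[0,\tau]$ be a short interval. The function $d_\infty(\gamma(s_0),\cdot)^2$ is Lipschitz near $\gamma(s_1)$. Joining $\gamma(s_0)$ to $\varphi^b_{s_1}(-\delta\eta)$ by a minimizer, we find for small $\delta>0$ a control $h$, supported in $I$, with $\|h\|_{L^1}\le3|I|$ and
\[
\psi^h(0)=-\delta\eta,\qquad 2\la\lambda,Kh\ra+\|h\|^2=\|b+h\|^2-\|b\|^2\le C_I\,\delta.
\]
By \eqref{eq:exp}, $|Kh+\delta\eta|\le C|I|\,\|h\|^2$. If $4C|I||\lambda|\le1$, it follows that $\|h\|^2=O(\delta)$. Thus $v=h/\sqrt\delta$ stays bounded as $\delta\to0$, while $Kv\to0$ and $\la\eta,q(v)\ra\to-1$. Since $K$ has finite rank, a small correction gives $v_I\in\ker K$, supported in $I$, with $\la\eta,q(v_I)\ra<0$.

If $I$ precedes $I'$, the mixed term in $q(v_I+v_{I'})$ is $\big(\int\partial F_{v_{I'}}\big)Kv_I=0$. Taking $3n+7$ disjoint intervals concludes the proof.
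\end{proof}

\subsection{A smoothing lemma}

The next lemma says that, at a non-degenerate pair, fluctuations of size $\eps$ regularize at scale $\eps^2$ in all directions. This remains true in the presence of a steep exponential weight.

\begin{lemma}\label{l:smooth}
Let $\KK$ be a compact set of non-degenerate pairs on a Euclidean space $E$. Consider maps $(z,h)\mapsto\psi^h(z)\in\R^n$, defined on a fixed neighbourhood of $0$ in $\R^n\times E$, with fixed bounds on all derivatives, such that
\[
\psi^0(z)=z,\qquad\psi^h(0)=Kh+q(h)+O(|h|^3),\qquad(K,q)\in\KK.
\]
Let $\xi$ range in a bounded subset of $E$, and put $L(v)=\exp(-\la\xi,v\ra/\eps-|v|^2/2)$. There are a smooth probability density $\chi$ supported in the unit ball of $E$, and constants $R,C,\eps_0$, such that for all these data, all $\eps\le\eps_0$, all smooth $g\ge0$, and $j=1,2$,
\[
\Big|\partial_z^j\big|_{z=0}\int_E\chi(v)L(v)\,g(\psi^{\eps v}(z))\,dv\Big|\le C\eps^{-2j}\int_{|v|\le R}L(v)\,g(\psi^{\eps v}(0))\,dv.
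\]
\end{lemma}

\begin{proof}
Let
\[
T=\big(\mathrm{Id}+\eps^{-2}(K^*K+\xi\otimes\xi)\big)^{-1/2},\qquad E_0=\ker K\cap\xi^\perp.
\]
Then $\|T\|\le1$, $\|KT\|\le\eps$, $|T\xi|\le\eps$ and $\|\eps T^{-1}\|\le C$. Moreover $T$ is the identity on $E_0$, which has codimension at most $n+1$. For $|v|\le1$ define
\begin{equation}\label{eq:Psi}
\Psi_v(z,w)=\frac{\psi^{\eps(v+Tw)}(\eps^2z)-\eps Kv}{\eps^2}=z+\frac{KTw}\eps+q(v+Tw)+O(\eps).
\end{equation}
The remainder is $O(\eps)$ with all its derivatives, on bounded sets of $(z,w)$. In particular $\Psi_v$ is uniformly smooth on such sets.

\medskip
\textbf{Upper bound.} \emph{Let $\vartheta$ be supported in the unit ball of $E$, with given bounds on its derivatives. For $|z|\le1$, the image of $\vartheta(w)dw$ under $\Psi_v(z,\cdot)$ has a density which is uniformly bounded, together with its first two derivatives in $z$.}

By compactness there is $c>0$ such that, for every unit $\eta$, either $|K^*\eta|\ge c$, or $\la\eta,q\ra\le-c|\cdot|^2$ on a subspace of dimension $3n+7$. In the first case let $e=K^*\eta/|K^*\eta|$. The derivative of $\la\eta,\Psi_v\ra$ along the bounded vector $\eps T^{-1}e$ is $|K^*\eta|+O(\eps)\ge c/2$. In the second case we intersect the subspace with $E_0$, and we find that $\la\eta,\Psi_v\ra$ is uniformly concave in $w$ along a subspace of dimension $2n+6$. By integration by parts in the first case, and by stationary phase in the second,
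\[
\Big|\int e^{-i\mu\la\eta,\Psi_v(z,w)\ra}\vartheta(w)\,dw\Big|\le C(1+\mu)^{-n-3},\qquad\mu\ge0.
\]
Each derivative in $z$ costs a factor $1+\mu$. Fourier inversion proves the claim.

\medskip
\textbf{Lower bound.} \emph{There are $\delta\in(0,1)$ and $R_1,c>0$ such that, for $|v|\le\delta$ and small $\eps$, the image of the Lebesgue measure of $\{|w|\le R_1\}$ under $\Psi_v(0,\cdot)$ is at least $c$ times the Lebesgue measure of $\{|\zeta|\le\delta\}$.}

Arguing by contradiction, it suffices to find such constants along a subsequence of any sequence of data with $\eps\to0$ and $v\to0$. We may assume that $(K,q)\to(\bar K,\bar q)\in\KK$ and $E_0\to\bar E_0\subset\ker\bar K$. Recall that a quadratic map with values in $\R^l$, all of whose non-zero scalar projections have negative index at least $l$, has a zero at which it is a submersion \cite[Lemma 20.8]{ASach}. This applies to $\bar q|_{\bar E_0}$ modulo the image of $\bar K$. Hence
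\[
\bar\Psi:\bar E_0\times E\to\R^n,\qquad\bar\Psi(v',e)=\bar q(v')+\bar Ke,
\]
has a regular zero. Let $\Pi$ be the orthogonal projection on $E_0$. By \eqref{eq:Psi}, the maps $(v',e)\mapsto\Psi_v(0,\Pi v'+\eps T^{-1}e)$ converge to $\bar\Psi$ locally in $C^1$. Therefore $\Psi_v(0,\cdot)$ has a zero in a fixed ball, at which its differential has a uniformly bounded right inverse. Since $\Psi_v$ is bounded in $C^2$, the claim follows from the implicit function theorem.

\medskip
\textbf{Conclusion.} Choose $\delta'\le\delta/2$ so that, for small $\eps$, we have $|\Psi_v(z,w)|<\delta$ whenever $|v|\le2\delta'$ and $|z|,|w|\le\delta'$. Let $\chi$ be supported in $\{|v|\le\delta'\}$, and call $I(z)$ the integral to be differentiated. Replace $v$ by $v+Tw$ and average against $\chi(w)dw$. This gives
\[
I(\eps^2z)=\int_{|v|\le2\delta'}L(v)\int\vartheta_v(w)\,g\big(\eps Kv+\eps^2\Psi_v(z,w)\big)\,dw\,dv,
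\]
where $\vartheta_v(w)=\chi(w)\chi(v+Tw)L(v+Tw)/L(v)$. Since $|T\xi|\le\eps$, the ratio $L(v+Tw)/L(v)$ is uniformly smooth and bounded below for bounded $w$. The two claims give, in turn,
\begin{align*}
\eps^{2j}|\partial^jI(0)|&\le C\int_{|v|\le2\delta'}L(v)\int_{|\zeta|\le\delta}g(\eps Kv+\eps^2\zeta)\,d\zeta\,dv\\
&\le C\int_{|v|\le2\delta'}\int_{|w|\le R_1}L(v+Tw)\,g\big(\psi^{\eps(v+Tw)}(0)\big)\,dw\,dv.
\end{align*}
Translating $v$ back yields the statement with $R=R_1+1$.
\end{proof}

\subsection{Proof of Theorem \ref{t:log}}\label{s:prooflog}

If \eqref{eq:log} holds, we multiply the first inequality by $t$ and use \eqref{eq:leandre} to obtain the bound of Definition \ref{d:lip}.

Conversely, let $M$ be Lipschitz at all scales, and let $\kappa,E,\KK$ be given by Lemma \ref{l:geom}. Fix $x,y,t$ and put
\[
\rho=d(x,y),\qquad\eps^2=\frac{2(1-\theta)t}{\rho^2},\qquad f=p_{\theta t}(x,\cdot),\qquad u=p_t(x,\cdot),
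\]
where $\theta\in(0,\frac12)$ will depend only on $M$. When $d(x,y)^2/t$ is bounded, \eqref{eq:log} follows from \eqref{eq:gauss}. So we may assume that $\eps$ is small, and we must prove that
\begin{equation}\label{eq:goal}
|\partial^ju(0)|\le C\eps^{-2j}u(0),\qquad j=1,2.
\end{equation}
Let $G(z)=G(z;\omega)=f(\varphi_1(z))$, so that $u=\E G$ by \eqref{eq:rep}. Let $f_*=1/V(x,\sqrt{\theta t})$. By \eqref{eq:gauss},
\[
f\ge cf_*e^{-Cd_\rho(x,\cdot)^2/\theta\eps^2},\qquad|Z_af|+|Z_aZ_{a'}f|\le C_\theta\,\eps^{-2r}f_*e^{-cd_\rho(x,\cdot)^2/\theta\eps^2},
\]
with $c,C$ independent of $\theta$. Apply Lemma \ref{l:flow}(a),(b) to a minimizing control from $y$ to $x$, which has norm one. We obtain
\[
u(0)\ge f_*\exp\Big(-\frac{1+o(1)}{2\eps^2}\Big)\qquad\text{as }\eps\to0,
\]
uniformly in $x,y,t$. Let $\Omega'=\Omega_{1+\kappa}\cap\{d_\rho(x,\varphi_1(y))\le\kappa\}$, and fix $\theta\le c\kappa^2$. Lemma \ref{l:flow}(a),(c) and H\"older's inequality with exponent $1+\kappa$ give, for small $\eps$,
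\begin{equation}\label{eq:bad1}
\E\big[\one_{\omega\notin\Omega'}|\partial^jG(0)|\big]\le C\eps^{-2r}f_*\big(e^{-(1+\kappa)/2\eps^2}+e^{-1/\eps^2}\big)\le u(0).
\end{equation}

Let $\Omega''$ be the set of $\omega\in\Omega_2$ whose pair $(K,q)|_E$ belongs to $\KK$. If $\omega\in\Omega'$, the control $b$ in its decomposition satisfies \eqref{eq:almost}, by Lemma \ref{l:flow}(b). For $|v|\le1$, the pair of $\omega-\eps Jv$ differs from $(K^b,q^b)$ by $O(\eps)$. Hence, by Lemma \ref{l:geom},
\begin{equation}\label{eq:incl}
\Omega'-\eps Jv\subset\Omega'',\qquad\forall v\in E,\ |v|\le1.
\end{equation}

Define $\xi\in E$ by $\la\xi,v\ra=\int_0^1v\,d\omega$. Since $E$ consists of step functions, $\xi$ is bounded on $\Omega_2$. Thus Lemma \ref{l:smooth} applies uniformly to $\omega\in\Omega''$, with $g=G(\cdot\,;\omega)$. By \eqref{eq:var}, $G(\psi^{\eps v}(z);\omega)=G(z;\omega+\eps Jv)$. The Cameron--Martin formula \eqref{eq:CM} then gives $u(z)=\E[L(v)G(\psi^{\eps v}(z))]$ for every $v\in E$. In particular
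\[
u(z)=\E\,I(z),\qquad I(z)=\int_E\chi(v)L(v)\,G(\psi^{\eps v}(z))\,dv.
\]
By Lemma \ref{l:smooth},
\[
\E\big[\one_{\Omega''}|\partial^jI(0)|\big]\le C\eps^{-2j}\int_{|v|\le R}\E\big[L(v)G(\psi^{\eps v}(0))\big]dv\le C\eps^{-2j}u(0).
\]
By \eqref{eq:CM}, \eqref{eq:incl} and \eqref{eq:bad1},
\[
\E\big[\one_{\omega\notin\Omega''}|\partial^jI(0)|\big]\le\int_E\chi(v)\,\E\big[\one_{\omega-\eps Jv\notin\Omega''}|\partial^jG(0)|\big]dv\le u(0).
\]
Lemma \ref{l:flow}(c) justifies differentiation under the expectation, and \eqref{eq:goal} follows. \hfill\qedsymbol

\section{The matrix Harnack inequality}\label{s:matrix}

This section is devoted to the following statement.

\begin{prop}\label{p:matrix}
Let $M$ be Lipschitz at all scales and uniformly controllable. There is $C$ such that $X^2\log p_t(x,\cdot)\ge-C/t$ for all $x\in M$, $t\in(0,1]$, and $X=\sum v_iX_i$ with $v\in\R^k$, $|v|=1$.
\end{prop}

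Fix $x,y,t$. This time we run the diffusion only for a small fraction $\theta\le\frac12$ of the time. Put
\[
\rho=d(x,y),\qquad\eps^2=\frac{2\theta t}{\rho^2},\qquad Z=\rho X,\qquad f=p_{(1-\theta)t}(x,\cdot),\qquad G=f\circ\varphi_1,
\]
so that $u:=p_t(x,\cdot)=\E G$. As before, once $\theta$ is fixed we may assume that $\eps$ is small. We must prove that $Z^2\log u(0)\ge-C\eps^{-2}$.

Let $\Omega=\Omega_{1/8}$ and $f_*=1/V(x,\sqrt t)$. By \eqref{eq:gauss}, $u(0)\ge cf_*e^{-C\theta/\eps^2}$ with $C$ independent of $\theta$. Moreover $f$, $Z_af$ and $Z_aZ_{a'}f$ are bounded by $C\eps^{-2r}f_*$. So is $(Z_af)^2/f$, because a non-negative function on $\R$ satisfies $f'^2\le2f\sup|f''|$. Since $\PP(\Omega^c)\le e^{-1/128\eps^2}$, Lemma \ref{l:flow}(c) allows us to fix $\theta$ so small that, for every $l\ge0$,
\begin{equation}\label{eq:bad2}
\eps^{-l}\,\E\Big[\one_{\Omega^c}\,\NN^l\Big(G+|\partial G|+|\partial^2G|+\frac{|\partial G|^2}G\Big)(0)\Big]\le C_l\,u(0).
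\end{equation}
If $\omega\in\Omega$, then $\frac14\le d_\rho(x,\cdot)\le\frac74$ on $\varphi_1(\B)$. Theorem \ref{t:log} and Lemma \ref{l:flow}(c) give
\begin{equation}\label{eq:good}
|\partial^jG|\le C\eps^{-2j}G\quad\text{on }\B,\qquad j=1,2,\quad\omega\in\Omega.
\end{equation}
Finally, let $K$ be the linear map associated with $\omega$. We define the regularized Gramian and the regularized cost of $Z$ by
\[
\Gamma=KK^*+\eps^2\,\mathrm{Id},\qquad\Lambda=\la\Gamma^{-1}Z(0),Z(0)\ra\le C\eps^{-2}.
\]

\subsection{Integration by parts}

\begin{lemma}\label{l:ibp}
We have $u(0)\,Z^2\log u(0)\ge-C\eps^{-2}\big(u(0)+\E[\one_\Omega\,G(0)\Lambda]\big)$.
\end{lemma}

\begin{proof}
Let $h=K^*\Gamma^{-1}Z(0)$. Since $KK^*\le\Gamma$ and $Z(0)-Kh=\eps^2\Gamma^{-1}Z(0)$,
\begin{equation}\label{eq:h}
\|h\|^2\le\Lambda,\qquad|Z(0)-Kh|^2\le\eps^2\Lambda.
\end{equation}
Let $D_e$ be the Malliavin derivative along $\omega\mapsto\omega+Je$, let $D^*$ be the adjoint of $D$, and put $S=D^*h$. The random variables that we differentiate are smooth in the sense of Malliavin, because $\Gamma\ge\eps^2$. The commutation rule between $D$ and $D^*$ \cite[Sec.~1.3]{Nualart} reads
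\begin{equation}\label{eq:comm}
D_hS=\eps^{-2}\|h\|^2+\tr\big((Dh)^2\big)+D^*(D_hh).
\end{equation}
Regard $G$ and $u$ as functions of $\sigma$ along the curve $e^{\sigma Z}(0)$. Primes denote derivatives in $\sigma$, and everything is evaluated at $\sigma=0$. With $h=h(\omega)$ frozen, let
\[
g(\sigma)=G\big(e^{\sigma Z}(0);\omega-\sigma Jh\big)=G\big(z(\sigma);\omega\big),\qquad z(\sigma)=\psi^{-\sigma h}(e^{\sigma Z}(0)).
\]
The first expression gives $g'=G'-D_hG$ and $g''=G''-2D_hG'+D^2G(h,h)$. Hence
\[
G''=g''+2D_hg'+D_hD_hG+D_{D_hh}G.
\]
We take expectations, integrate by parts and use \eqref{eq:comm}:
\[
u'=\E[g'+GS],\qquad u''=\E\Big[g''+2g'S+G\big(S^2-\eps^{-2}\|h\|^2-\tr((Dh)^2)\big)\Big].
\]
By the Cauchy--Schwarz inequality, $u'^2/u\le\E[(g'+GS)^2/G]$. All terms containing $S$ cancel, and we obtain
\begin{equation}\label{eq:key}
u\,(\log u)''\ge\E\Big[g''-\frac{g'^2}G-G\big(\eps^{-2}\|h\|^2+\|Dh\|_{\mathrm{HS}}^2\big)\Big].
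\end{equation}

By \eqref{eq:var}, $D_eF_i(s)=\int_0^s[F_e(s'),F_i(s)]\,ds'$, so that $\|DK\|_{\mathrm{HS}}\le C\NN^2$. Furthermore
\[
D_eh=(\mathrm{Id}-K^*\Gamma^{-1}K)(D_eK)^*\Gamma^{-1}Z(0)-K^*\Gamma^{-1}(D_eK)h.
\]
Here $\|\mathrm{Id}-K^*\Gamma^{-1}K\|\le1$, $|\Gamma^{-1}Z(0)|\le\sqrt\Lambda/\eps$ and $\|K^*\Gamma^{-1}\|\le1/\eps$. Thus
\[
\|Dh\|^2_{\mathrm{HS}}\le C\NN^4\eps^{-2}\Lambda.
\]
By \eqref{eq:h}, $|z'|^2\le\eps^2\Lambda$ and $|z''|\le C\NN^2(1+\Lambda)$. On $\Omega$, inequality \eqref{eq:good} therefore gives $|g''|+g'^2/G\le C\eps^{-2}(1+\Lambda)G$. By \eqref{eq:bad2}, the contribution of $\Omega^c$ to \eqref{eq:key} is at least $-Cu(0)$.
\end{proof}

\subsection{Typical paths are almost geodesics}

Recall that the geodesic equation is $b=K^*\eta$. We regard the path $\omega$ itself as an element of $H$, and we measure its failure to solve the integrated equation by
\begin{equation}\label{eq:Theta}
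\Theta^2=\min_{\eta\in\R^n}\Big(\eps^{-2}\|\omega-JK^*\eta\|^2+|\eta|^2\Big),\qquad\Theta\ge0.
\end{equation}

\begin{lemma}\label{l:EL}
We have $\E[\one_\Omega\,G(0)\,e^{\Theta/2}]\le Cu(0)$.
\end{lemma}

\begin{proof}
Let $(e_j)$ be an orthonormal basis of $H$, and let $(g_j)$ be independent standard Gaussian variables, independent of $\omega$. Since $J$ is Hilbert--Schmidt, $w=\sum g_jJ^*e_j$ is a Gaussian element of $H$. Call $\nu$ its law. Almost surely,
\[
\ell:=\eps^{-1}\int_0^1w\,d\omega=\eps^{-1}\sum_jg_j\la e_j,\omega\ra.
\]
For fixed $\omega$, the variable $\ell-\la\eta,Kw\ra/\eps$ is thus centred Gaussian with variance $\eps^{-2}\|\omega-JK^*\eta\|^2$. Define
\[
\pi_\omega(w)=\det\big(\mathrm{Id}+\eps^{-2}KJ^*JK^*\big)^{1/2}\exp\Big(-\frac{|Kw|^2}{2\eps^2}\Big).
\]
Then $\pi_\omega\nu$ is a probability measure. It is the law of $w$ conditioned on $Kw/\eps+g_0=0$, where $g_0$ is an independent standard Gaussian vector of $\R^n$. By Gaussian regression, under $\pi_\omega\nu$ the variable $\ell$ is centred Gaussian with variance $\Theta^2$. Conditioning decreases covariances, so $\|w\|^2$ and $|Kw|^2/\eps^2$ have means at most $\|J\|_{\mathrm{HS}}^2$ and $n$. Hence, for a constant $C_1=C_1(n,k)$, the set
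\[
\Sigma_\omega=\{w\ :\ \ell\le-\Theta/2,\ \|w\|\le C_1,\ |Kw|\le C_1\eps\}
\]
has $\pi_\omega\nu$-measure at least $1/4$.

Let $\omega\in\Omega$, $w\in\Sigma_\omega$ and $\tilde\omega=\omega+\eps Jw$. By \eqref{eq:exp}, $|\psi^{\eps w}(0)|\le C\eps^2$. Then \eqref{eq:good} gives $G(0;\omega)\le CG(0;\tilde\omega)$. By \eqref{eq:var}, the linear map $\tilde K$ of $\tilde\omega$ satisfies $\|\tilde K-K\|\le C\eps$. It follows that $|\tilde Kw|\le C\eps$, and that the quadratic form $|\eta|^2+\eps^{-2}\|JK^*\eta\|^2$ is comparable with the one built from $\tilde K$. So are their determinants, and $\pi_\omega(w)\le C\pi_{\tilde\omega}(w)$. Integrating over $\Sigma_\omega$, we find
\[
\one_\Omega\,G(0;\omega)\,e^{\Theta/2}\le C\int G(0;\omega+\eps Jw)\,\pi_{\omega+\eps Jw}(w)\,e^{-\ell-\|w\|^2/2}\,\nu(dw).
\]
By Fubini's theorem and \eqref{eq:CM}, the expectation of the last integral equals
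\[
\E\Big[G(0)\int\pi_\omega\,d\nu\Big]=u(0).\qedhere
\]
\end{proof}

\subsection{The cost along an almost geodesic}

\begin{lemma}\label{l:cost}
On $\Omega$ we have $\Lambda\le C(1+\Theta)^3$.
\end{lemma}

\begin{proof}
Write $\omega=\eps W'+Jb$ as in Lemma \ref{l:flow}, and let $\eta$ attain the minimum in \eqref{eq:Theta}. Then $|\eta|\le\Theta$. Since $\|K-K^b\|\le C\eps$, the function $e=J(b-(K^b)^*\eta)$ satisfies $\|e\|\le C\eps(1+\Theta)$.

Let $\Xi_s=(\varphi^b_s(0),\partial\varphi^b_s(0))$. While $\Xi_s$ is close to $(0,\mathrm{Id})$, we have $\dot\Xi=\mathbf V(\Xi)b$ and $F^b_i(s)(0)=\mathbf F_i(\Xi_s)$, for uniformly smooth maps $\mathbf V$ and $\mathbf F=(\mathbf F_i)$. The corresponding curve $\bar\Xi$ of the normal geodesic with covector $\eta$ solves the same equation with $\la\eta,\mathbf F(\bar\Xi)\ra$ in place of $b$. Let $\sigma=\sigma_1/(1+\Theta)$, where $\sigma_1\le\min\{1,\sigma_0\}$ is a small constant. Both curves stay close to $(0,\mathrm{Id})$ on $[0,\sigma]$. There $b=\la\eta,\mathbf F(\Xi)\ra+\dot e$, and an integration by parts gives
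\[
\Xi_s=\Xi_0+\int_0^s\mathbf V(\Xi)\la\eta,\mathbf F(\Xi)\ra\,ds'+\mathbf V(\Xi_s)e(s)-\int_0^s\Big(\frac d{ds'}\mathbf V(\Xi)\Big)e\,ds'.
\]
Since $\|b\|\le1$, it follows that
\[
|\Xi_s-\bar\Xi_s|\le C\big(|e(s)|+\|e\|\big)+C|\eta|\int_0^s|\Xi-\bar\Xi|\,ds'.
\]
As $\sigma|\eta|\le1$, Gr\"onwall's lemma yields $\|\Xi-\bar\Xi\|_{L^2(0,\sigma)}\le C\eps(1+\Theta)$. By Lemma \ref{l:flow}(b), the same bound holds for $F_i(s)(0)-F_i^\eta(s)(0)$, where $F_i$ are the fields of $\omega$. We now apply \eqref{eq:uc} to the covector $\sigma\eta$. For every $\zeta$,
\[
\la\zeta,Z(0)\ra^2\le\frac C\sigma\int_0^\sigma\sum_i\la\zeta,F_i^\eta(s)(0)\ra^2ds\le\frac C\sigma\Big(\|K^*\zeta\|^2+\eps^2(1+\Theta)^2|\zeta|^2\Big).
\]
The right hand side is at most $C(1+\Theta)^3\la\Gamma\zeta,\zeta\ra$. We conclude by choosing $\zeta=\Gamma^{-1}Z(0)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:matrix}}

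Lemmas \ref{l:EL} and \ref{l:cost} give $\E[\one_\Omega G(0)\Lambda]\le Cu(0)$. By Lemma \ref{l:ibp}, $Z^2\log u(0)\ge-C\eps^{-2}$. Since $Z=\rho X$ and $\eps^2\rho^2=2\theta t$, this is the statement. \hfill\qedsymbol

\section{Proof of the equivalence theorem}\label{s:end}

The implication (ii)$\Rightarrow$(v) is Proposition \ref{p:uc}. We prove the remaining ones.

\subsection{From controllability to Li--Yau}

Assume (v). Proposition \ref{p:matrix} gives (iv) for the heat kernel and $t\le1$. On a Carnot group it extends to all $t$ by dilations. On a compact manifold it extends because $p_t(x,\cdot)$ converges to a positive constant in $C^2$, exponentially fast and uniformly in $x$. For $u=e^{t\Delta}f$ and $X=\sum v_iX_i$, the Cauchy--Schwarz inequality gives
\[
u\,X^2\log u\ge\int_Mp_t(x,\cdot)\,X^2\log p_t(x,\cdot)\,f(x)\,d\mis(x),
\]
and (iv) follows.

To pass from (iv) to (iii) we take the trace, and we must bound $\sum\dv_\mis(X_i)X_i\log u$. This term vanishes on Carnot groups. On a compact manifold $|X_ip_t|\le Cp_t/t$, by Theorem \ref{t:log} and the convergence just recalled. Hence $|X_i\log u|\le C/t$.

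\subsection{From Li--Yau to measure contraction}

Assume (iii). It applies to $p_{t+\delta}(x,\cdot)$ for every $\delta>0$, and hence to $p_t(x,\cdot)$. Fix $x$ and a bounded set $A$ with $\mis(A)>0$. For $\eps,s\in(0,1]$ let $U_s=-2\eps\log p_{\eps s}(x,\cdot)$. Then
\[
\partial_sU_s=\eps\Delta U_s-\tfrac12|\nabla U_s|^2,\qquad\Delta U_s\le\frac Ns,\qquad|\nabla U_s|\le C\,\frac{d_x+1}s,
\]
the last bound by Theorem \ref{t:log}. Let $\gamma$ solve $\dot\gamma=\nabla U_s(\gamma)$ on $(0,1]$, with $\gamma(1)$ uniformly distributed in $A$. On each interval $[\delta,1]$ these curves are bounded and Lipschitz, uniformly in $\eps$. The diffeomorphism $\gamma(1)\mapsto\gamma(\delta)$ has Jacobian
\[
\mathcal J_\delta=\exp\Big(-\int_\delta^1\Delta U_s(\gamma(s))\,ds\Big)\ge\delta^N.
\]
So the law of $\gamma(\delta)$ is at most $\delta^{-N}\mis/\mis(A)$. Differentiating $U_s(\gamma(s))$, we get
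\[
\frac12\int_\delta^1|\nabla U_s(\gamma(s))|^2ds=U_1(\gamma(1))-U_\delta(\gamma(\delta))+\eps\log\mathcal J_\delta.
\]
Since $\gamma(\delta)$ stays in a bounded set, $\E\log\mathcal J_\delta\le\E\mathcal J_\delta$ is bounded above independently of $\eps$. Let $\eps\to0$ along a sequence for which the laws of $\gamma$ converge. By \eqref{eq:leandre} and the lower semicontinuity of the energy, the limit satisfies
\[
\E\Big[\int_\delta^1|\dot\gamma|^2ds+\frac{d(x,\gamma(\delta))^2}\delta-d(x,\gamma(1))^2\Big]\le0,\qquad\forall\delta\in(0,1).
\]
The quantity in brackets is non-negative. It vanishes for all rational $\delta$ only if $\gamma$ is a constant speed minimizer starting from $x$. The bound on the law of $\gamma(\delta)$ passes to the limit, and $\MCP(0,N)$ holds.

\subsection{From measure contraction to comparison}

This step is standard, see \cite{BaRi,BR20}. Let $y\notin\cut(x)\cup\{x\}$. Points close to $y$ are joined to $x$ by a unique minimizer, and for small $s$ its point at time $e^{-s}$ is given by the flow of $-\nabla\f_x$. By $\MCP(0,N)$, the Jacobian of this flow is at least $e^{-Ns}$. Differentiating at $s=0$ gives $\Delta\f_x(y)\le N$. The proof of Theorem \ref{t:main} is complete. \hfill\qedsymbol

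\section{Applications}\label{s:app}

\subsection{Proof of Theorem \ref{t:app}}

Fat distributions have step at most two, so the structures in (a), (b) and (c) are Lipschitz at all scales. They satisfy a measure contraction property: by \cite[Cor.~9.24]{BMR} in case (a), and by the two main theorems of \cite{BaRi} in cases (b) and (c). Hence Theorem \ref{t:main} applies. For the last statement, take the compact, equiregular, ideal structure of step two of \cite[Thm.~1]{RZ}. It satisfies no measure contraction property, for any smooth measure, so (iii) fails.

It remains to give a Lipschitz Carnot group of step three. Consider the complex Lie algebra with basis $e_1,\dots,e_4$ and relations $[e_1,e_2]=e_3$, $[e_2,e_3]=e_4$. Over $\R$ it is stratified, of rank four and step three. Fix any scalar product on the first layer. Along a non-constant geodesic with control $u=u_1e_1+u_2e_2$, an abnormal covector $\lambda$ is the real part of a complex covector with components $h_1=h_2=0$, $h_3$, $h_4$. The Goh condition gives $h_3=0$, hence $h_4\ne0$. From $\dot h_3=u_2h_4$ we get $u_2=0$ and $u_1\ne0$. The generalized Legendre form
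\[
v\mapsto\la\lambda,[[u,v],v]\ra=-\operatorname{Re}(h_4u_1v_2^2)
\]
is then indefinite. So no non-constant geodesic satisfies both the Goh and the generalized Legendre conditions. This implies that $d$ is locally Lipschitz off the diagonal, see \cite{AL,BoRi}. \hfill\qedsymbol

\subsection{The dimension in the Heisenberg group}\label{s:heis}

Consider $\R^3$ with $X_1=\partial_1-\frac{x_2}2\partial_3$ and $X_2=\partial_2+\frac{x_1}2\partial_3$. It satisfies $\MCP(0,5)$ \cite{Juillet}. The heat kernel from the origin is even in $x_3$. On the plane $x_3=0$ it is a constant multiple of $t^{-2}\Phi(a/t)$, where $a=(x_1^2+x_2^2)/4$ and, by Mehler's formula and Laplace's method,
\[
\Phi(a)=\int_\R\frac\lambda{\sinh\lambda}\,e^{-a\lambda\coth\lambda}\,d\lambda=\sqrt{\frac{3\pi}a}\,e^{-a}\Big(1-\frac1{10a}+O(a^{-2})\Big),\qquad a\to\infty.
\]
The expansion can be differentiated, and $\phi=-\Phi'/\Phi=1+\frac1{2a}-\frac1{10a^2}+O(a^{-3})$. At $t=1$ and $x_3=0$ we obtain
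\[
|\nabla\log p_t|^2-\partial_t\log p_t=2+a\phi(\phi-1)=\frac52+\frac3{20a}+O(a^{-2}).
\]
Thus \eqref{eq:LY} fails for $N=5$, and the change of dimension in Theorem \ref{t:main} cannot be avoided.

\appendix

\section{Heat kernels and stochastic flows}\label{s:prel}

\subsection{Heat kernel bounds}

Let $V(x,\rho)$ be the measure of the ball of centre $x$ and radius $\rho$. It is doubling in $\rho$ \cite{NSW}. For $t\le1$, $0\le j\le2r$ and $i_1,\dots,i_j\le k$, we have \cite{JS,KS,VSC}
\begin{equation}\label{eq:gauss}
p_t(x,\cdot)\ge\frac{c\,e^{-Cd_x^2/t}}{V(x,\sqrt t)},\qquad|X_{i_1}\cdots X_{i_j}p_t(x,\cdot)|\le\frac{C\,e^{-cd_x^2/t}}{t^{j/2}\,V(x,\sqrt t)}.
\end{equation}
Moreover, by L\'eandre's theorem \cite{Leandre}, locally uniformly on $M\times M$,
\begin{equation}\label{eq:leandre}
\lim_{t\to0}4t\log p_t(x,y)=-d(x,y)^2.
\end{equation}

\subsection{Stochastic flows}

Fix $y$ and $\rho$ as in Section \ref{s:lin}. Let $W$ be a standard Brownian motion in $\R^k$ on $[0,1]$, and let $\omega=\eps W$. Let $\varphi_s$ be the flow of the Stratonovich equation
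\[
dz=\sum_{i=1}^kZ_i(z)\circ d\omega^i+\eps^2Z_0(z)\,ds,\qquad Z_0=\frac\rho2\sum_{i=1}^k\dv_\mis(X_i)Z_i.
\]
Its generator is $\frac12\eps^2\rho^2\Delta$, so that
\begin{equation}\label{eq:rep}
\E\,f\circ\varphi_1=e^{\tau\Delta}f,\qquad\tau=\tfrac12\eps^2\rho^2.
\end{equation}
For $v\in H$ and measurable $\Phi\ge0$, the Cameron--Martin formula reads
\begin{equation}\label{eq:CM}
\E\,\Phi(\omega)=\E\Big[\Phi(\omega+\eps Jv)\exp\Big(-\frac1\eps\int_0^1v\,d\omega-\frac{\|v\|^2}2\Big)\Big].
\end{equation}
We solve the equation pathwise, in the sense of rough paths \cite{FV}. The paths with a canonical lift form a set of full measure, invariant under scaling and under translation by $JH$. For these paths we define $F_i(s)=\varphi_s^*Z_i$, and then $\psi^h,K,q$ as in Section \ref{s:lin}. By approximation with smooth paths, \eqref{eq:var} holds for all $h$ simultaneously: the flow of $\omega+Jh$ is $\varphi_s\circ\psi_s^h$.

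Fix a compact symmetric set $\cA$ of paths, whose lifts are bounded in $\frac52$-variation, with $\PP(W\in\cA)\ge\frac12$. Let
\[
\Omega_R=\{\eps W'+Jb\ :\ W'\in\cA,\ \|b\|\le R\}.
\]

\begin{lemma}\label{l:flow}
The following hold for small $\eps$, uniformly in $y$ and $\rho$.
\begin{itemize}
\item[(a)] $\PP(\omega\notin\Omega_R)\le e^{-R^2/2\eps^2}$, and $\PP(\omega\in\eps\cA+Jb)\ge\frac12e^{-\|b\|^2/2\eps^2}$.
\item[(b)] If $\omega=\eps W'+Jb$ with $W'\in\cA$ and $\|b\|\le3$, then for all $s$, $j$ and $z$,
\[
\|F_i(s)-F_i^b(s)\|_{C^j(\B)}\le C_j\eps,\qquad d_\rho(\varphi_s(z),\varphi^b_s(z))\le C\eps^{1/r}.
\]
\item[(c)] There is a random variable $\NN\ge1$, bounded on $\Omega_3$ and with bounded moments of every order, such that $\|F_i(s)\|_{C^2(\B)}\le\NN$ and, for all smooth $f$, on $\B$,
\[
|\partial(f\circ\varphi_1)|\le\NN\max_a|Z_af|\circ\varphi_1,\qquad|\partial^2(f\circ\varphi_1)|\le\NN\max_{a,a'}\big(|Z_af|+|Z_aZ_{a'}f|\big)\circ\varphi_1.
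\]
\end{itemize}
\end{lemma}

\begin{proof}
The first bound in (a) is Borell's inequality \cite{Borell}. The second follows from \eqref{eq:CM}, Jensen's inequality and the symmetry of $\cA$.

The rest is standard for fixed $\rho$, and we explain the uniformity. The $X_a$ span $TM$ and have length at most $r$. Hence, for $i=0,\dots,k$, we have $[Z_i,Z_a]=\sum_{a'}(c_i)_{aa'}Z_{a'}$, with matrices $c_i$ bounded in every $C^j(M)$ uniformly in $\rho\le\rho_0$. On a Carnot group they are constant. It follows that
\begin{equation}\label{eq:ufg}
\varphi_s^*Z_a=\sum_{a'}A_{aa'}(s)Z_{a'},\qquad dA=\sum_{i=1}^kc_i(\varphi_s)A\circ d\omega^i+\eps^2c_0(\varphi_s)A\,ds,\qquad A(0)=\mathrm{Id}.
\end{equation}
The same holds for $\varphi^b$, with $b\,ds$ in place of $d\omega$ and without the drift. Thus $(\varphi,A)$ solves an equation with uniformly smooth coefficients, linear in $A$. The $C^j(M)$ norms of $A$ and $A^{-1}$, maximized over $s$, have bounded moments \cite{Kunita}.

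In the setting of (b), the lift of $\omega$ is at distance $O(\eps)$ from that of $Jb$, in the inhomogeneous variation metric. The solution of a rough equation and its spatial derivatives are locally Lipschitz functions of the driving path and of the vector fields \cite[Ch.~10--12]{FV}. So $A$ is $O(\eps)$-close in $C^j(M)$ to the matrix of $b$. The same continuity, applied in a bounded number of charts \eqref{eq:chart} along the trajectory of $b$, gives the bound on $d_\rho$.

Finally, by \eqref{eq:chart} the coordinate fields on $\B$ are uniformly smooth combinations of the $Z_a$, and $Z_a(f\circ\varphi_1)=\sum_{a'}A^{-1}_{aa'}(1)\,(Z_{a'}f)\circ\varphi_1$. This proves (b) and (c), with $\NN$ a polynomial in the $C^2$ norms of $A$ and $A^{-1}$.
\end{proof}

\end{document}
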